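\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,parskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{assu}[theo]{Assumption}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}

\title{\Large The Critical Regularity for the Existence of Invariant Means on Gauge Groups}
\author{Claude}
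\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension $d\geq 3$ and let $K$ be a compact, connected, non-abelian Lie group. In this paper we show that the critical order of differentiability for amenability of the group of maps from $M$ into $K$ equals one. The group is not amenable in the H\"older and Sobolev topologies of any order $s>1$. It is amenable in those of any order $s<1$, and this holds in every dimension. Finally, we apply our results to a question of Carey and Grundling: for $d\geq3$, none of the Sobolev gauge groups $H^{s}(M,K)$, $s>d/2$, is amenable. The order $s=1$ itself is left open.
\end{abstract}

\section{Introduction}

A topological group is amenable if each of its continuous actions on a compact space has an invariant probability measure. For locally compact groups there are many ways to test this property, most of them based on Haar measure. For infinite dimensional groups the tools are fewer; see \cite{GH} for a survey and \cite{ST} for a criterion of F{\o}lner type.

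Basic examples of infinite dimensional groups are the gauge groups, that is, the groups of maps from a compact manifold $M$ into a compact Lie group $K$. In a quantum gauge theory such a group acts on a $C^{*}$-algebra of fields, and amenability guarantees that gauge invariant states exist. For this reason Carey and Grundling \cite{CG} asked whether the groups $C^{k}(M,SU(n))$, $C^{\infty}(M,SU(n))$ and $H^{k}(M,SU(n))$ are amenable in their natural topologies. The base that they had in mind is a compactified space-time.

Amenability becomes easier when the topology is weakened. It holds for the topology of convergence in measure (see \cite{Glasner}), and it is proved in \cite{CG} for the weak topology inherited from the $C^{*}$-algebra of continuous matrix functions. For the natural topologies, the published results known to us concern a base of dimension one. The groups of continuous paths and loops are amenable by the work of Malliavin and Malliavin \cite{MM}. Pestov proved that the groups of paths and loops of class $H^{1}$ are skew-amenable \cite{Pestov1}, and later that they are amenable \cite{Pestov2}. Alekseev, Schmidt and Thom \cite{AST} extended the result for continuous paths to one-dimensional noncommutative CW complexes, and they list the group $C([0,1]^{2},U(n))$ as an open case.

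In this paper we consider the groups of finite regularity, and we locate the point of the H\"older and Sobolev scales at which amenability is lost. If $\dim M\geq 3$ and $K$ is not abelian, this point is one derivative. It depends neither on $M$, nor on $K$, nor on the integrability exponent. In particular the question of Carey and Grundling has a negative answer for all their Sobolev groups, and for $C^{k}$ with $k\geq2$. We do not decide the borderline order, which includes $C^{1}$. We also say nothing about orders $s\geq 1$ when $\dim M\leq 2$.

The two halves of the result have different proofs. Above the critical order we construct an obstruction to invariant means by induction on the scale. A cube contains about $\lambda^{d}$ cubes that are $\lambda$ times smaller. Moves on all of these can be carried out simultaneously by a word of length about $\lambda$ in a fixed finite set of maps, and a majority vote makes up for this length when $\lambda^{d}$ is much larger than $\lambda^{2}$. An average over small random perturbations then restores uniform continuity. Below the critical order we construct almost invariant random maps, one skeleton of a fine cubical complex at a time.

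Several devices in the proofs are borrowed. The majority vote uses pairwise independent sampling as in \cite{ChorGoldreich}. The short words come from Suzuki's product formulas \cite{Suzuki}; words of a similar kind are used in quantum signal processing \cite{LowChuang}. Small elements are written as commutators, as in the Solovay--Kitaev algorithm \cite{DN}. The identity \eqref{eqPW} is, in degree three, the Polyakov--Wiegmann formula \cite{PW}.

The paper has four further sections. Section \ref{secPrelim} fixes the notation and collects the known facts that we use. In Section \ref{secNeg} we prove non-amenability above the critical order (Theorem \ref{theoNeg}), and in Section \ref{secPos} we prove amenability below it (Theorem \ref{theoPos}). Section \ref{secAppl} contains the applications to gauge groups and invariant states.

\section{Preliminaries}\label{secPrelim}

\subsection{Amenable Groups}

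Let $G$ be a topological group. For $f:G\to\R$ and $h\in G$ we write $T_{h}f(g)=f(hg)$. A bounded function $f$ is \emph{right uniformly continuous} if $\sup|T_{u}f-f|\to0$ as $u\to1$. The group $G$ is \emph{amenable} if the space of these functions has a mean that is invariant under every $T_{h}$. We need the following permanence properties (see \cite{GH}, in particular Proposition 4.1).

\begin{prop}\label{propPermanence}
\begin{enumerate}
\item Abelian groups are amenable. If a closed normal subgroup $N$ and the quotient $G/N$ are amenable, then so is $G$.
\item If there is a continuous homomorphism with dense image from an amenable group into $G$, then $G$ is amenable.
\item A dense subgroup of $G$, with the induced topology, is amenable if and only if $G$ is.
\end{enumerate}
\end{prop}

\subsection{Groups of Maps}

\begin{assu}
Throughout, $M$ is a closed smooth manifold of dimension $d$, and $K$ is a compact connected Lie group of orthogonal matrices, with Lie algebra $\kk$. Matrices carry the operator norm $|\cdot|$.
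\end{assu}

\begin{defi}
A \emph{function algebra} is a Banach algebra $\cA$ of continuous real functions on $M$ that contains $C^{\infty}(M)$ as a dense subspace. We denote by $\cA(M,K)$ the closure of $C^{\infty}(M,K)$ in the algebra of matrices over $\cA$.
\end{defi}

Since inversion is transposition, $\cA(M,K)$ is a topological group. By Proposition \ref{propPermanence}, it is amenable exactly when $C^{\infty}(M,K)$ is amenable in the topology of $\cA$. If a smooth map $u$ is close to $1$ in this topology, the logarithmic series gives
\begin{equation}\label{eqLog}
u=e^{Y},\qquad Y\in C^{\infty}(M,\kk),\qquad \|Y\|_{\cA}\leq C\|u-1\|_{\cA}.
\end{equation}

\begin{exam}
The spaces $C^{s}(M)$, $s\geq0$, are function algebras. When $s$ is not an integer, this symbol will mean the closure of the smooth functions in the H\"older norm. The Sobolev spaces $W^{s,p}(M)$ with $1\leq p<\infty$ and $sp>d$ are function algebras too, and $W^{s,p}(M,K)$ is the group of all maps of this class from $M$ into $K$. We write $H^{s}=W^{s,2}$.
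\end{exam}

\subsection{Product Formulas}

The statements in this subsection hold in every unital Banach algebra, with constants that do not depend on the algebra. Comparing power series gives
\begin{equation}\label{eqTwoExp}
\|e^{A}e^{B}-e^{A+B}\|\leq C\|A\|\,\|B\|,\qquad \|A\|,\|B\|\leq1.
\end{equation}
Write $(U,V)=UVU^{-1}V^{-1}=1+(UV-VU)U^{-1}V^{-1}$. By induction on $b$, if all $\|A_{i}\|\leq t\leq 1$, then
\begin{equation}\label{eqComm}
(e^{A_{1}},(e^{A_{2}},\dots,e^{A_{b}})\dots)=1+[A_{1},[A_{2},\dots,A_{b}]\dots]+O(t^{b+1}).
\end{equation}
The next result is due to Suzuki \cite{Suzuki}.

\begin{theo}\label{theoSuzuki}
Let $m,P\geq1$ be integers and let $B>0$. There is a constant $C$ with the following property. If $\|A_{1}\|,\dots,\|A_{m}\|\leq B$ and $\nu\geq1$ is an integer, then $e^{A_{1}+\dots+A_{m}}$ is within $C\nu^{-P}$ of a product of at most $C\nu$ factors $e^{tA_{i}}$, $t\in\R$.
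\end{theo}

\subsection{Homotopy Groups and Invariant Forms}

\begin{prop}\label{propForms}
Let $j\geq1$ and let $m$ be the rank of $\pi_{j}(K)$. There exist a homomorphism $\iota:\Z^{m}\to\pi_{j}(K)$, a closed $\R^{m}$-valued $j$-form $\omega$ on $K$ and an $\R^{m}$-valued $(j-1)$-form $\vartheta$ on $K\times K$ satisfying:
\begin{enumerate}
\item Integration of $\omega$ defines a homomorphism $v:\pi_{j}(K)\to\Z^{m}$ with finite kernel, and $v\circ\iota$ is the identity.
\item The restriction of $\vartheta$ to each set $\{k\}\times K$ is zero. If $\mu,p_{1},p_{2}:K\times K\to K$ are the multiplication and the projections, then
\begin{equation}\label{eqPW}
\mu^{*}\omega=p_{1}^{*}\omega+p_{2}^{*}\omega+d\vartheta.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The group $\pi_{j}(K)$ is finitely generated. By the theorems of Samelson and Cartan--Serre, integration identifies $\pi_{j}(K)\otimes\R$ with the dual of the space of primitive classes in $H^{j}(K;\R)$ (see \cite{MilnorMoore} and its appendix). Choose a basis of $\pi_{j}(K)$ modulo torsion. Let the components of $\omega$ be the bi-invariant forms that represent the dual basis. This gives (1), and primitivity gives \eqref{eqPW} for some $\vartheta$.

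The form $d\vartheta$ is invariant under left translations of the first variable, and it restricts to zero on each $\{k\}\times K$. Average $\vartheta$ over these translations. Its restriction to $\{k\}\times K$ is then a closed form $\vartheta_{0}$ that does not depend on $k$. Replace $\vartheta$ by $\vartheta-p_{2}^{*}\vartheta_{0}$.
\end{proof}

\section{Non-Amenability Above the Critical Order}\label{secNeg}

\begin{assu}
In this section $d\geq3$ and $K$ is not abelian.
\end{assu}

Our first main result gives an obstruction to invariant means that is continuous in a very weak norm.

\begin{theo}\label{theoNeg}
Let $s>1$. There exist a finite family $(h_{z})$ in $C^{\infty}(M,K)$, bounded functions $F_{z}$ on $C^{\infty}(M,K)$ and a constant $C$ satisfying, for all $g\in C^{\infty}(M,K)$:
\begin{enumerate}
\item $\sum_{z}\big(F_{z}(h_{z}g)-F_{z}(g)\big)\geq1$.
\item $|F_{z}(e^{Y}g)-F_{z}(g)|\leq C\|Y\|_{W^{s,1}}$ for every $Y\in C^{\infty}(M,\kk)$.
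\end{enumerate}
Consequently, if a function algebra $\cA$ is continuously embedded in $W^{s,1}(M)$, then $\cA(M,K)$ is not amenable.
\end{theo}

The construction takes place on the cube $Q=[-1,1]^{d}$. Until we return to the proof of Theorem \ref{theoNeg}, we assume that $\kk$ is simple. Let $G=C^{\infty}(Q,K)$ and $\lieg=C^{\infty}(Q,\kk)$. Let $G_{R}$ be the set of $g\in G$ whose first partial derivatives are bounded by $R$.

Choose $H$ in a Cartan subalgebra so that one simple root takes the value $1$ on $H$ and the others vanish. Then $\Ad(e^{tH})$ is a trigonometric polynomial in $t$, of some degree $q\geq1$. A non-zero vector $X$ in the real root plane of that root satisfies
\[
2\cos(t)X=\Ad(e^{tH})X+\Ad(e^{-tH})X.
\]
Since $\Ad(K)X$ spans $\kk$, for every $Z\in\kk$ there is an identity
\begin{equation}\label{eqCos}
\cos(t)Z=\sum_{\nu}\Ad(k_{\nu}e^{\pm tH})Z_{\nu},\qquad k_{\nu}\in K,\quad |Z_{\nu}|\leq C|Z|,
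\end{equation}
with a bounded number of terms.

For $\xi\in\Z^{d}$ let $E^{\xi}(x)=e^{(\xi\cdot x)H}$, and put $E_{l}(x)=e^{x_{l}H}$. We call $A=\Ad(kE^{\xi})Z$ a \emph{helix} of frequency $|\xi|_{\infty}$ and amplitude $|Z|$. Its exponential is
\begin{equation}\label{eqBlock}
e^{A}=kE^{\xi}e^{Z}E^{-\xi}k^{-1}.
\end{equation}

Fix $0<\epsilon<1/4$ and an integer $r\geq12(d+1)/\epsilon$. Let $\lambda$ be a large prime, and set
\begin{equation}\label{eqParam}
\kappa=\lceil\lambda^{\epsilon/(4d+4)}\rceil,\qquad b=5q,\qquad \tau=\lambda^{-30b},\qquad \sigma=\lambda^{-5}\tau,\qquad L=\lambda^{10}/\tau.
\end{equation}
Thus $\kappa^{d+1}\leq C\lambda^{\epsilon/4}$ and $\kappa^{r}\geq\lambda^{3}$. Until $\lambda$ is fixed, the constants $C$ depend only on $K$, $d$ and $\epsilon$. The symbol $o(1)$ refers to $\lambda\to\infty$ and is uniform in all other data.

Fix a basis $(X_{a})$ of $\kk$ and an integer $J$, independent of $\lambda$, such that $\kappa^{J}\geq L^{3}$. Let $S$ be the family formed by $E_{1},\dots,E_{d}$ and the constant maps $\exp(\kappa^{-j}X_{a})$, $0\leq j\leq J$. Its cardinality does not depend on $\lambda$. A \emph{word} is a product of members of $S$ and their inverses.

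Each $k\in K$ is a product of a bounded number of elements $e^{tX_{a}}$ with $|t|\leq1$. Expanding $t$ in base $\kappa$, we see that
\begin{equation}\label{eqDigits}
\text{each $k\in K$ is within $CL^{-3}$ of a word of at most $C\kappa$ constant letters.}
\end{equation}

For $\Omega\geq1$ and a smooth matrix function $A$ on $Q$ we define
\[
|A|_{\Omega}=\sum_{|\alpha|\leq r}\frac{\Omega^{-|\alpha|}}{\alpha!}\sup_{Q}|\partial^{\alpha}A|,\qquad
\|A\|_{\Omega}=\sum_{|\alpha|\leq r}\frac{\Omega^{-|\alpha|}}{\alpha!}\,2^{-d}\!\int_{Q}|\partial^{\alpha}A|.
\]
Both norms decrease as $\Omega$ grows. The first is submultiplicative and dominates the second. Both $\|AB\|_{\Omega}$ and $\|BA\|_{\Omega}$ are at most $|A|_{\Omega}\|B\|_{\Omega}$.

Constant elements of $G$ have norm $1$, and $|E_{l}^{\pm1}|_{\Omega}\leq e^{C/\Omega}$. Hence a product $w$ of constants and of at most $\ell$ letters $E_{l}^{\pm1}$ satisfies $|w|_{\ell}\leq C$. It follows that
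\begin{equation}\label{eqWordNorm}
|w|_{\lambda}\leq C(1+\ell/\lambda)^{r}.
\end{equation}

For $f:G\to\R$ and $Y\in\lieg$ let
\[
p_{f}(Y)=\sup_{g\in G,\ t\neq0}\frac{|f(e^{tY}g)-f(g)|}{|t|}.
\]
By subdivision, the supremum is unchanged if $t$ is restricted to a neighborhood of zero. Let $[f]$ be the least $B\in[0,\infty]$ such that
\[
|f|\leq B\qquad\text{and}\qquad p_{f}(Y)\leq BL\lambda^{j(1+\epsilon)}\|Y\|_{\lambda^{j+1}}\quad\forall\,Y\in\lieg,\ j=0,1,\dots
\]
For a family $f=(f_{z})_{z\in S}$ we write $Df=\sum_{z}(T_{z}-1)f_{z}$. We call the family \emph{admissible} if
\begin{equation}\label{eqAdm}
|f_{z}|\leq\lambda^{1+\epsilon}\qquad\text{and}\qquad p_{f_{z}}(Y)\leq L\lambda^{j(1+\epsilon)}\|Y\|_{\lambda^{j}}\quad\forall\,Y\in\lieg,\ j=0,1,\dots
\end{equation}
Equivalently, $[f_{z}]\leq\lambda^{1+\epsilon}$ and $p_{f_{z}}\leq L\|\cdot\|_{1}$, where the subscript means $\Omega=1$.

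Most of the work goes into the following proposition.

\begin{prop}\label{propNeg}
If $\lambda$ is large enough, there is an admissible family $f$ with $Df\geq1$ on $G$.
\end{prop}

We divide its proof into several lemmas. The first one lists some elementary rules.

\begin{lemm}\label{lemmRules}
There is $c_{0}>0$, depending only on $K$, such that the following holds whenever $[f]<\infty$.
\begin{enumerate}
\item If $h,h'\in G$ and $\eta=|h-h'|_{\lambda}|h'|_{\lambda}\leq c_{0}$, then $|T_{h}f-T_{h'}f|\leq2L[f]\eta$.
\item The map $p_{f}$ is a semi-norm, $p_{T_{h}f}(Y)=p_{f}(\Ad(h)Y)$, and $[T_{h}f]\leq|h|_{\lambda}^{2}[f]$.
\item If $w$ is a word of length $\ell$, then $(T_{w}-1)f=Df'$, where each $f'_{z}$ is a sum of at most $\ell$ functions $\pm T_{v}f$ with $v$ an initial subword of $w$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) We have $|hh'^{-1}-1|_{\lambda}\leq\eta$. Hence $h=e^{Y}h'$ with $Y\in\lieg$ and $|Y|_{\lambda}\leq2\eta$.

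(2) Subadditivity follows from (1) and the limit $(e^{tY/n}e^{tY'/n})^{n}\to e^{t(Y+Y')}$. The other two assertions follow from $he^{tY}=e^{t\Ad(h)Y}h$.

(3) Telescope along the initial subwords of $w$, using $T_{vz}f-T_{v}f=(T_{z}-1)T_{v}f$.
\end{proof}

We next define a random element of $G$ which, on many small cubes, looks like a random letter. Let $n=\lfloor\lambda/8\rfloor$ and $N=n^{d}$. For $i\in\{0,\dots,n-1\}^{d}$ put $\phi_{i}(y)=(y+2\pi i)/\lambda$. The cubes $\phi_{i}(Q)$ are disjoint subsets of $Q$.

Write each $z\in S$ as $z=\exp(\psi_{z}Z_{z})$ on $Q$. Here $Z_{z}\in\kk$ is bounded, and $\psi_{z}$ is a fixed function in $C_{c}^{\infty}((-\pi,\pi)^{d})$ that equals $1$ or a coordinate on $Q$. Let $\Sigma=S\times\{+,-\}$. For $e=(z,\pm)\in\Sigma$ we put $\bar e=(z,\mp)$ and $z_{e}=z^{\pm1}$.

Fix smooth functions $\chi_{e}$ on $\R/2\pi\Z$ with disjoint supports, each equal to $1$ on some arc. Choose sets $P_{e}\subseteq\Z/\lambda\Z$, all of the same cardinality $\rho\lambda$ with $\rho\geq1/C$, such that $\chi_{e}(2\pi t/\lambda)=1$ for $t\in P_{e}$.

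Let $(\theta,\beta)$ be uniformly distributed on $\{0,\dots,\lambda-1\}^{d}\times\{0,\dots,\lambda-1\}$. For $e=(z,\pm)$ define
\[
\Psi_{e}(t,y)=\pm\chi_{e}(t-\theta\cdot y/\lambda)\,\psi_{z}(y)Z_{z},\qquad y\in[-\pi,\pi]^{d},
\]
and extend it periodically in $y$. This is a smooth function on $(\R/2\pi\Z)^{d+1}$. Each of its derivatives is bounded uniformly in $\lambda$ and $\theta$. Let
\begin{equation}\label{eqPattern}
W(x)=\prod_{e\in\Sigma}\exp\Psi_{e}(\theta\cdot x+2\pi\beta/\lambda,\ \lambda x).
\end{equation}
Because $\lambda$ is prime, the residues $t_{i}=\theta\cdot i+\beta$ modulo $\lambda$ are uniform and pairwise independent. Substituting $x=\phi_{i}(y)$ in \eqref{eqPattern} gives
\begin{equation}\label{eqLocal}
W\circ\phi_{i}=z_{e}\quad\text{on }Q,\qquad\text{whenever }t_{i}\in P_{e}.
\end{equation}

\begin{lemm}\label{lemmVote}
Let $f$ be admissible and suppose that $Df\geq1$ on $G_{R}$. There are functions $F$ on $G$, depending on $(\theta,\beta)$, such that $[F]\leq C$ and $\Exp\,(T_{W}-1)F\geq2-o(1)$ on $G_{\lambda R}$.
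\end{lemm}

\begin{proof}
Put $\Phi(g,(z,+))=f_{z}(zg)$ and $\Phi(g,(z,-))=-f_{z}(g)$. Then
\[
\sum_{e}\Phi(g,e)=Df(g),\qquad \Phi(z_{e}g,\bar e)=-\Phi(g,e).
\]
Define
\[
U^{+}(g)=\sum_{i}\sum_{e}1_{\{t_{i}\in P_{e}\}}\Phi(g\circ\phi_{i},e),\qquad
U^{-}(g)=\sum_{i}\sum_{e}1_{\{t_{i}\in P_{e}\}}\Phi(g\circ\phi_{i},\bar e).
\]
By \eqref{eqLocal} we have $U^{-}(Wg)=-U^{+}(g)$. Let $\chi(t)=\max(-1,\min(t,1))$ and $F=-\chi(2U^{-}/\rho N)$. Since $\chi$ is odd,
\[
(T_{W}-1)F=\chi(2U^{+}/\rho N)+\chi(2U^{-}/\rho N).
\]
If $g\in G_{\lambda R}$, then every $g\circ\phi_{i}$ lies in $G_{R}$, and so $\Exp\,U^{\pm}(g)\geq\rho N$. By pairwise independence, the variance of $U^{\pm}(g)$ is at most $N\lambda^{2+2\epsilon}$. Chebyshev's inequality gives
\begin{equation}\label{eqCheb}
\Prob\big(U^{\pm}(g)<\rho N/2\big)\leq C\lambda^{2+2\epsilon-d}=o(1).
\end{equation}
This proves the lower bound.

Finally, $|F|\leq1$. By \eqref{eqAdm} and a change of variables,
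\[
p_{F}(Y)\leq\frac{C}{N}L\lambda^{j(1+\epsilon)}\sum_{i}\|Y\circ\phi_{i}\|_{\lambda^{j}}\leq CL\lambda^{j(1+\epsilon)}\|Y\|_{\lambda^{j+1}}.\qedhere
\]
\end{proof}

\begin{lemm}\label{lemmLong}
Let $\gamma=\epsilon/(8r+4)$. If $\lambda$ is large, then for every $(\theta,\beta)$ there is a word $w$ of length at most $\lambda^{1+\gamma}$ with $|W-w|_{\lambda}\leq L^{-2}$.
\end{lemm}

\begin{proof}
Let $\nu=\lceil\lambda^{\gamma/(d+4)}\rceil$. Truncate the Fourier series of each $\Psi_{e}$ at degree $\nu$. In the norm $|\cdot|_{\lambda}$, this changes $W$ by less than any power of $1/\lambda$.

For a given $e$, the terms of the series commute. So the truncated map is a product of at most $C\nu^{d+1}$ factors
\[
\exp\big(\cos(\xi\cdot x+\beta')Z\big),\qquad \xi\in\Z^{d},\quad|\xi|_{\infty}\leq C\nu\lambda,\quad |Z|\leq C.
\]
By the rapid decay of the Fourier coefficients, all its partial products are bounded in the norm $|\cdot|_{\lambda}$.

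Apply Theorem \ref{theoSuzuki} to the sum \eqref{eqCos}, in the algebra of periodic matrix functions of $t$ of class $C^{r}$. Then substitute $t=\xi\cdot x+\beta'$. This approximates each factor, with error $C_{P}\nu^{r-P}$, by a product of at most $C_{P}\nu$ elements of the form \eqref{eqBlock}.

The whole product now contains at most $C_{P}\nu^{d+3}\lambda$ letters $E_{l}^{\pm1}$ and at most $C_{P}\nu^{d+2}$ constants. By \eqref{eqWordNorm}, its partial products have norm at most $C\lambda^{r\gamma}$ for large $\lambda$. By telescoping, the total error is at most $C_{P}\lambda\nu^{r-P}$. Since $L$ is a fixed power of $\lambda$, we can fix $P$ so that this error is $o(L^{-2})$.

Finally, replace the constants by words using \eqref{eqDigits}. This adds $o(\lambda)$ letters and an error of at most $C\lambda^{(2r+1)\gamma}L^{-3}=o(L^{-2})$.
\end{proof}

The last two lemmas enlarge the set on which $Df$ is positive, but they lose the bound $p_{f_{z}}\leq L\|\cdot\|_{1}$. We will recover it by averaging.

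Let $V_{m}\subseteq\lieg$ be the space of $\kk$-valued trigonometric polynomials with frequencies $|\xi|_{\infty}\leq m$. We use the basis formed by the non-zero functions $\cos(\xi\cdot x)X_{a}$ and $\sin(\xi\cdot x)X_{a}$, with $\xi$ taken modulo sign. We denote by $\langle Y\rangle$ the sum of the absolute values of the coordinates of $Y$.

For $m\leq\lambda$ we have $|Y|_{\lambda}\leq C\langle Y\rangle$ on $V_{m}$. The operators $\Ad(k)$ and $\Ad(E^{\xi})$ are uniformly bounded for $\langle\cdot\rangle$, and $\Ad(E^{\xi})$ raises frequencies by at most $q|\xi|_{\infty}$. Moreover, every $Y\in\lieg$ has a decomposition
\begin{equation}\label{eqJackson}
Y=Y_{0}+Y_{1},\qquad Y_{0}\in V_{\kappa},\qquad \langle Y_{0}\rangle\leq C\kappa^{d}\|Y\|_{1},\qquad \|Y_{1}\|_{\lambda}\leq C\lambda^{-3}\|Y\|_{1}.
\end{equation}
To obtain it, extend $Y$ to a periodic function with comparable $W^{r,1}$ norm (see \cite{Stein}, Chapter VI), and let $Y_{0}$ be a de la Vall\'ee Poussin mean. Jackson's inequality bounds the $L^{1}$ norm of $\partial^{\alpha}Y_{1}$ by $C\kappa^{|\alpha|-r}\|Y\|_{1}$ for $|\alpha|\leq r$.

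\begin{lemm}\label{lemmShort}
Let $\Theta\in V_{5q\kappa}$ have coordinates in $[-1,1]$. There is a word $w$ of length at most $C\kappa^{d+1}$, depending measurably on $\Theta$, that satisfies:
\begin{enumerate}
\item $|e^{\tau\Theta}-w|_{\lambda}\leq C\lambda\tau^{1+1/b}$.
\item Every initial subword of $w$ has the form $u_{0}v_{0}$, where $|u_{0}-1|_{\lambda}\leq C\lambda\tau^{1/b}$ and $v_{0}=k_{1}E^{\xi}k_{2}E^{\xi'}k_{3}$ with $k_{i}\in K$ and $|\xi|_{\infty},|\xi'|_{\infty}\leq\kappa$.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $\kk=[\kk,\kk]$, each $X_{a}$ is a sum of iterated brackets of length $b$. A sine or cosine of frequency at most $b\kappa$ is a sum of boundedly many products of $b$ sines and cosines of frequency at most $\kappa$. Together with \eqref{eqCos}, this expresses $\tau\Theta$ as a sum of at most $C\kappa^{d}$ brackets $[A_{1},[A_{2},\dots,A_{b}]\dots]$. Here the $A_{i}$ are helices of frequency at most $\kappa$ and amplitude at most $C\tau^{1/b}$.

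Multiply the corresponding group commutators. By \eqref{eqComm}, the product is
\[
1+\tau\Theta+O(\kappa^{d}\tau^{1+1/b}+\kappa^{2d}\tau^{2}).
\]
It consists of at most $C\kappa^{d}$ blocks of the form \eqref{eqBlock}. Replace the constants in each block using \eqref{eqDigits}. This gives a word $w$ of the stated length that satisfies (1).

Each complete block is within $C\tau^{1/b}$ of $1$. In an initial subword, let $u_{0}$ be the product of the complete blocks, and let $v_{0}$ be the remaining part of a block. This gives (2).
\end{proof}

\begin{lemm}\label{lemmSmooth}
Let $R\geq1$. Suppose that $[f_{z}]\leq C\lambda^{1+\epsilon/4}$ for all $z$, and that $Df\geq2-o(1)$ on $G_{\lambda R}$. If $\lambda$ is large, there is an admissible family $f'$ with $Df'\geq1$ on $G_{2R}$.
\end{lemm}

\begin{proof}
Let $\Xi\in V_{4q\kappa}$ and $\Theta\in V_{5q\kappa}$ be independent random elements whose coordinates are independent and uniform on $[-1,1]$. We use the crude bounds $[f_{z}]\leq\lambda^{2}$ and $\langle\Xi\rangle,\langle\Theta\rangle\leq\lambda$. Define
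\[
\tilde f_{z}(g)=\Exp f_{z}(e^{\sigma\Xi}g).
\]
By Lemma \ref{lemmRules}(2), $[\tilde f_{z}]\leq C[f_{z}]$.

\textbf{Step 1} We show that
\begin{equation}\label{eqLow}
p_{\tilde f_{z}}(Y)\leq C\lambda^{-3}L\langle Y\rangle,\qquad\forall\,Y\in V_{4q\kappa}.
\end{equation}
Let $t$ be small. In the formula for $\tilde f_{z}(e^{tY}g)$, replace $e^{\sigma\Xi}e^{tY}$ by $e^{\sigma\Xi+tY}$. By \eqref{eqTwoExp} and Lemma \ref{lemmRules}(1), the error is at most $C\lambda^{3}L\sigma|t|\langle Y\rangle$. The laws of $\sigma\Xi+tY$ and $\sigma\Xi$ differ in total variation by at most $|t|\langle Y\rangle/\sigma$. Therefore
\[
p_{\tilde f_{z}}(Y)\leq C(\lambda^{3}L\sigma+\lambda^{2}/\sigma)\langle Y\rangle,
\]
and \eqref{eqLow} follows from \eqref{eqParam}.

\textbf{Step 2} We show that
\begin{equation}\label{eqAveraged}
\Exp\,D\tilde f(e^{\tau\Theta}g)\geq2-o(1),\qquad\forall\,g\in G_{2R}.
\end{equation}
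Let $h\in S\cup\{1\}$ and $\Xi'=\Ad(h^{-1})\Xi$, which belongs to $V_{5q\kappa}$. Then
\[
\Exp\tilde f_{z}(he^{\tau\Theta}g)=\Exp f_{z}(he^{\sigma\Xi'}e^{\tau\Theta}g).
\]
Replacing $e^{\sigma\Xi'}e^{\tau\Theta}$ by $e^{\sigma\Xi'+\tau\Theta}$ produces an error of at most $C\lambda^{4}L\sigma\tau=C\lambda^{9}\tau$.

Conditionally on $\Xi$, the laws of $\sigma\Xi'+\tau\Theta$ and $\tau\Theta$ differ in total variation by at most $C\lambda\sigma/\tau$. So removing $\sigma\Xi'$ produces an error of at most $C\lambda^{3}\sigma/\tau=C\lambda^{-2}$.

Hence the left side of \eqref{eqAveraged} equals $\Exp\,Df(e^{\tau\Theta}g)+o(1)$. Since $e^{\tau\Theta}g\in G_{2R+1}\subseteq G_{\lambda R}$, we obtain \eqref{eqAveraged}.

\textbf{Step 3} Let $w$ be the word that Lemma \ref{lemmShort} associates with $\Theta$. Replacing $e^{\tau\Theta}$ by $w$ in \eqref{eqAveraged} produces an error of at most $C\lambda^{3}L\tau^{1+1/b}=C\lambda^{-17}$. Thus
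\[
D\tilde f+\Exp\,(T_{w}-1)D\tilde f\geq1\qquad\text{on }G_{2R}.
\]
By Lemma \ref{lemmRules}(3), the left side is $Df'$, where each $f'_{z}$ is an average of sums of at most $C\lambda^{\epsilon/4}$ functions
\[
\pm T_{hv}\tilde f_{z'},\qquad z'\in S,\quad h\in S\cup\{1\},\quad v\text{ an initial subword of }w.
\]
As $|hv|_{\lambda}\leq C$, we get $[f'_{z}]\leq C\lambda^{1+\epsilon/2}\leq\lambda^{1+\epsilon}$.

It remains to prove that $p_{f'_{z}}\leq L\|\cdot\|_{1}$. Decompose $Y$ as in \eqref{eqJackson}, and write $v=u_{0}v_{0}$ as in Lemma \ref{lemmShort}(2). Then $\Ad(hv)Y=Y'+Y''$, where $Y'=\Ad(hv_{0})Y_{0}$.

The frequencies of $Y'$ are at most $\kappa+2q\kappa+q\leq4q\kappa$, and $\langle Y'\rangle\leq C\lambda\|Y\|_{1}$. The remainder satisfies
\[
\|Y''\|_{\lambda}\leq C(\lambda^{-3}+\lambda^{2}\tau^{1/b})\|Y\|_{1}\leq C\lambda^{-3}\|Y\|_{1}.
\]
Apply \eqref{eqLow} to $Y'$, and the bound $[\tilde f_{z'}]\leq C\lambda^{2}$ to $Y''$. This gives
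\[
p_{\tilde f_{z'}}(\Ad(hv)Y)\leq C\lambda^{-1}L\|Y\|_{1}.
\]
Summing, $p_{f'_{z}}(Y)\leq C\lambda^{\epsilon/4-1}L\|Y\|_{1}\leq L\|Y\|_{1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propNeg}]
We first treat $G_{1}$. Fix an invariant inner product $(\cdot\,|\,\cdot)$ on $\kk$. Choose $\zeta\in C_{c}^{\infty}(\kk)$ with $\zeta(A)=(A|H)/(H|H)$ for $|A|\leq1+|H|$. Put
\[
f_{E_{1}}(g)=2^{-d}\int_{Q}\zeta(A_{g}),\qquad A_{g}=(\partial_{1}g)g^{-1},
\]
and let the other $f_{z}$ be zero. Since $A_{E_{1}g}=H+\Ad(E_{1})A_{g}$ and $\Ad(E_{1})H=H$, we have $Df=1$ on $G_{1}$.

The derivative of $A_{e^{tY}g}$ in $t$ is $\partial_{1}Y+[Y,A_{e^{tY}g}]$. Because $\zeta$ has compact support, it follows that $p_{f_{E_{1}}}(Y)\leq C\Omega\|Y\|_{\Omega}$ for all $\Omega\geq1$. So this family is admissible for large $\lambda$.

Now suppose that $f$ is admissible and $Df\geq1$ on $G_{R}$, where $R\geq1$. Take $F$ from Lemma \ref{lemmVote} and $w$ from Lemma \ref{lemmLong}. By Lemma \ref{lemmRules}(1) and \eqref{eqWordNorm},
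\[
\Exp\,(T_{w}-1)F\geq2-o(1)\qquad\text{on }G_{\lambda R}.
\]
By Lemma \ref{lemmRules}(2)--(3) and \eqref{eqWordNorm}, the left side is $Df'$ with
\[
[f'_{z}]\leq C\lambda^{1+\gamma}\lambda^{2r\gamma}=C\lambda^{1+\epsilon/4}.
\]
Lemma \ref{lemmSmooth} then gives an admissible family $f''$ with $Df''\geq1$ on $G_{2R}$.

How large $\lambda$ must be does not depend on $R$ or on $f$. We fix such a $\lambda$ and obtain, by induction, admissible families $f^{(m)}$ with $Df^{(m)}\geq1$ on $G_{2^{m}}$. Their pointwise limit along a free ultrafilter still satisfies \eqref{eqAdm}. It satisfies $Df\geq1$ on $\bigcup_{m}G_{2^{m}}=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoNeg}]
Since $K$ is not abelian, there is a surjective homomorphism $\pi:K\to\bar K$ onto a compact group with simple Lie algebra. Apply Proposition \ref{propNeg} to $\bar K$, with $\epsilon<s-1$. Identify an open subset of $M$ with $\R^{d}$ and put
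\[
F_{z}(g)=f_{z}(\pi\circ g|_{Q}).
\]
Let $h_{z}=\exp(\psi_{z}Z'_{z})$, extended by $1$, where $Z'_{z}\in\kk$ is a lift of $Z_{z}$. Then (1) holds.

Let $Y\in C^{\infty}(M,\kk)$. Multiply $d\pi\circ Y$ by a fixed cut-off function equal to $1$ near $Q$. Take the Littlewood--Paley decomposition $\sum_{j\geq0}Y_{j}$ of the result, with ratio $\lambda$. The embedding of $W^{s,1}$ in $B^{s}_{1,\infty}$ and Bernstein's inequality (see \cite{Triebel}) give
\[
\|Y_{j}\|_{\lambda^{j}}\leq C\lambda^{-js}\|Y\|_{W^{s,1}},
\]
where $C$ may now depend on $\lambda$ and $s$. The series converges in $C^{\infty}(Q)$, and $p_{f_{z}}$ is a continuous semi-norm on $\lieg$. By \eqref{eqAdm},
\[
|F_{z}(e^{Y}g)-F_{z}(g)|\leq\sum_{j}p_{f_{z}}(Y_{j})\leq CL\sum_{j}\lambda^{j(1+\epsilon-s)}\|Y\|_{W^{s,1}}.
\]
This proves (2).

Finally, let $\cA$ be continuously embedded in $W^{s,1}(M)$. By (2) and \eqref{eqLog}, the functions $F_{z}$ are right uniformly continuous in the topology of $\cA$. An invariant mean applied to (1) would give $0\geq1$.
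\end{proof}

\begin{rema}
The hypothesis $d\geq3$ is used only in \eqref{eqCheb}. The critical order comes from Lemma \ref{lemmLong}: changing the scale by a factor $\lambda$ costs a factor only slightly larger than $\lambda$.
\end{rema}

\section{Existence of Invariant Means Below the Critical Order}\label{secPos}

In this section there is no restriction on the dimension, and $K$ is any compact connected Lie group. Our second main result shows that the condition $s>1$ in Theorem \ref{theoNeg} cannot be replaced by $s>s_{0}$ for any $s_{0}<1$.

\begin{theo}\label{theoPos}
For every $0<\alpha<1$ the group $C^{\alpha}(M,K)$ is amenable.
\end{theo}

We deduce it from the existence of almost invariant random maps on a cube.

\begin{prop}\label{propPos}
Assume that $K$ is simply connected, and let $d\geq1$ and $0<\alpha<1$. There are random Lipschitz maps $g_{n}:[0,1]^{d}\to K$ with the following property. For each smooth $h_{0}:[0,1]^{d}\to K$, the map $g_{n}$ can be coupled with a copy $g'_{n}$ of itself so that
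\[
\|g'_{n}(h_{0}g_{n})^{-1}-1\|_{C^{\alpha}}\to0\quad\text{in probability.}
\]
\end{prop}

We begin with a single cell. Let $j\geq1$ and $I=[0,1]^{j}$. We denote by $\cG(I)$ and $\cG(\partial I)$ the groups of Lipschitz maps into $K$. The norm $\|\cdot\|$ is the supremum plus the Lipschitz constant.

Fix a bounded linear extension operator $\mathrm{Ext}$ from Lipschitz functions on $\partial I$ to Lipschitz functions on $I$. For $u\in\cG(\partial I)$ close to $1$ put $\hat u=\exp(\mathrm{Ext}\log u)$. Then $\|\hat u-1\|\leq C\|u-1\|$.

Let $\cN$ be the group of $F\in\cG(I)$ that equal $1$ on $\partial I$. Its identity component $\cN_{0}$ is open in $\cN$ and is generated by exponentials. Approximating continuous maps by Lipschitz maps shows that $\cN/\cN_{0}=\pi_{j}(K)$.

Let $\cE=\cG(I)/\cN_{0}$. Its elements are the homotopy classes of maps relative to $\partial I$. We write $[F]$ for the class of $F$, and $\partial c$ for the boundary value of a class $c$. The homomorphism $\partial$ is a covering of an open subgroup of $\cG(\partial I)$, with local section $u\mapsto[\hat u]$. Its kernel $\pi_{j}(K)$ is central, since $\cE$ is connected.

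We say that $c'$ is \emph{$\epsilon$-close} to $c$ if $c'=[U]c$ with $\|U-1\|\leq\epsilon$. For small $\epsilon$ we then have $[U]=[\hat u]$, where $u=U|_{\partial I}$.

\begin{lemm}\label{lemmFill}
Let $\cC\subseteq\cE$ be compact and invariant under left multiplication by $K$. Let $0<\theta<1$ and $A>0$. There are a compact set $\cC'\subseteq\cG(I)$, a constant $C$ and a Borel family of probability measures $(\nu_{c})_{c\in\cC}$ on $\cC'$ satisfying:
\begin{enumerate}
\item The measure $\nu_{c}$ is concentrated on the class $c$, and $\nu_{kc}=k\nu_{c}$ for $k\in K$.
\item If $\epsilon$ is small and $c'$ is $\epsilon$-close to $c$, there is a coupling $(F,F')$ of $\nu_{c}$ and $\nu_{c'}$ with $\Prob(\|F-F'\|>C\epsilon^{\theta})\leq C\epsilon^{A}$.
\end{enumerate}
\end{lemm}

\begin{proof}
It is enough to define $\nu_{c}$ on the compact set $\cC_{1}$ of classes in $\cC$ that take the value $1$ at the origin. We then extend it by the rule $\nu_{kc}=k\nu_{c}$. Normalizing two $\epsilon$-close classes in this way leaves them $C\epsilon$-close.

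Fix a small $a>0$. For $F_{i}\in\cG(I)$ let
\[
O_{i}=\{[\hat uF_{i}]:\|u-1\|<2a\}.
\]
For $c=[\hat uF_{i}]\in O_{i}$ put $s_{i}(c)=\hat uF_{i}$ and $\varphi_{i}(c)=\max(a-\|u-1\|,0)$. Outside $O_{i}$ put $\varphi_{i}=0$. Choose finitely many $F_{i}$ so that the sets $\{\varphi_{i}>0\}$ cover $\cC_{1}$.

For $c\in O_{i}\cap O_{l}$ we construct a path $H_{il}(c,t)$, $0\leq t\leq1$, inside the class $c$, from $s_{l}(c)$ to $s_{i}(c)$. Fix $c_{*}\in O_{i}\cap O_{l}$ and a piecewise exponential path $P_{t}$ in $c_{*}$ from $s_{l}(c_{*})$ to $s_{i}(c_{*})$. Write $c=[\hat y]c_{*}$, where $\|y-1\|\leq Ca$. The path $\hat yP_{t}$ lies in $c$. Its end points differ from $s_{l}(c)$ and $s_{i}(c)$ by left factors in $\cN$ that are within $Ca$ of $1$. Join them to these points using the logarithm of those factors, and concatenate. The resulting map $H_{il}$ is Lipschitz in $(\partial c,t)$.

Choose an integer $P\geq A/(1-\theta)$ and put $w_{i}=\varphi_{i}^{P}/\sum_{l}\varphi_{l}^{P}$. Let $\nu_{c}$ be the law of $H_{il}(c,t)$, where $i,l,t$ are independent, the indices have law $w(c)$, and $t$ is uniform. All these measures live on one compact set, and (1) holds.

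To prove (2), note that $|\varphi_{i}(c)-\varphi_{i}(c')|\leq C\epsilon$. Discard the indices with $\varphi_{i}(c)<\epsilon^{1-\theta}$. Their total weight is at most $C\epsilon^{A}$, for both $c$ and $c'$. The two conditioned weights, which we call $w$ and $w'$, satisfy
\[
|w_{i}/w'_{i}-1|\leq\eta,\qquad \eta=C\epsilon^{\theta}.
\]
For the remaining indices we also have $\|H_{il}(c,t)-H_{il}(c',t)\|\leq C\epsilon$. So it suffices to compare the laws of $H_{il}(c,t)$ under the weights $w$ and $w'$.

First keep $l$ fixed and change the law of $i$. For $t\geq\eta$, send $(i,t)$ to $(i,t')$, where
\[
1-t'=(1-t)w_{i}/w'_{i}.
\]
Then $t'\in[0,1]$ and $|t-t'|\leq\eta$. This map carries $w_{i}\,dt$ to $w'_{i}\,dt'$ on an interval that contains $[2\eta,1]$. The mass left over on either side has $t\leq2\eta$, so it lies within $C\eta$ of the point $s_{l}(c)$. We couple these two remainders by their normalized product.

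Next keep $i$ fixed and change the law of $l$ in the same way, using the end point $t=1$. The total displacement is at most $C\eta$.
\end{proof}

Now let $X=[0,n]^{d}$ be divided into unit cubes, and let $X^{j}$ be its $j$-skeleton. Each $j$-cell is identified with $I$ by means of the coordinates. We denote by $\cG(X^{j})$ the group of Lipschitz maps $X^{j}\to K$, and by $\|\cdot\|$ the maximum of the norms on the $j$-cells. From now on, constants and compact sets do not depend on $n$.

Since $X$ is contractible, the inclusion of $X^{j}$ in $X^{j+1}$ is null-homotopic. Hence a map on $X^{j}$ extends to $X^{j+1}$ if and only if it is null-homotopic, and in that case it extends to $X$.

Let $f\in\cG(X^{j-1})$ be null-homotopic. A \emph{system} over $f$ is a family $c=(c_{\sigma})$ in $\cE$, indexed by the $j$-cells, with two properties: $\partial c_{\sigma}=f|_{\partial\sigma}$, and representatives of the $c_{\sigma}$ form a null-homotopic map on $X^{j}$. Systems exist. By obstruction theory (see \cite{Whitehead}, Chapter V), the cocycle group $Z^{j}(X;\pi_{j}(K))$ acts simply transitively on them.

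This group can be infinite, so we cannot choose a system uniformly. We get around this by deforming $f$ at the same time. Take $m,\iota,\omega,\vartheta$ from Proposition \ref{propForms}, and extend $v$ to $\cE$ by
\[
v([F])=\int_{I}F^{*}\omega.
\]
For a system $c$, the cochain $v(c)=(v(c_{\sigma}))$ is a cocycle by Stokes' theorem, and hence a coboundary. With $\delta$ the coboundary operator, define
\begin{align*}
\Sigma(f)&=\{(c,x):c\text{ is a system over }f,\ x\in C^{j-1}(X;\R^{m}),\ \delta x=v(c)\},\\
B&=\{(z,y)\in Z^{j}(X;\pi_{j}(K))\times C^{j-1}(X;\R^{m}):\delta y=v(z)\},\\
\Lambda&=\{(\iota(\delta y),y):y\in C^{j-1}(X;\Z^{m})\}.
\end{align*}
The abelian group $B$ acts simply transitively on $\Sigma(f)$, and $\Lambda$ is a discrete subgroup of $B$. Modulo $\Lambda$ we can put all the coordinates of $y$ in $[0,1]$, and then only finitely many $z$ are possible. So $B/\Lambda$ is compact, and $\Sigma(f)/\Lambda$ has a unique $B$-invariant probability measure.

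Choose a smooth map $\gamma:\R^{m}\times[0,1]^{j-1}\to K$ with the following properties. It is $\Z^{m}$-periodic in the first variable. It equals $1$ when the first variable is zero, and when the second is near the boundary. For $y\in\Z^{m}$, the loop $t\mapsto\gamma(ty,\cdot)$ represents $\iota(y)$. A pointwise product of $m$ loops representing the generators has these properties.

For $x\in C^{j-1}(X;\R^{m})$ let $\gamma^{x}\in\cG(X^{j-1})$ equal $\gamma(x_{\tau},\cdot)$ on each $(j-1)$-cell $\tau$. The map $x\mapsto\gamma^{x}|_{\partial\sigma}$ has a unique continuous lift $x\mapsto\Gamma_{\sigma}(x)\in\cE$ with $\Gamma_{\sigma}(0)=1$. The family $\Gamma(x)$ is a system over $\gamma^{x}$, because it is a deformation of the trivial one.

If $y$ is integral, the loop $t\mapsto\gamma^{ty}|_{\partial\sigma}$ represents the sum of the $\iota(y_{\tau})$ over the faces of $\sigma$, with their incidence signs. After replacing $\gamma(x,\cdot)$ by $\gamma(-x,\cdot)$ if necessary, we therefore have
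\[
\Gamma(x+y)=\Gamma(x)\,\iota(-\delta y),\qquad y\in C^{j-1}(X;\Z^{m}).
\]
It follows that $c\,\Gamma(x)$, which is a system over $f\gamma^{x}$, depends only on the image of $(c,x)$ in $\Sigma(f)/\Lambda$.

\begin{lemm}\label{lemmCompare}
Let $K$ be simply connected. Suppose that $f,f'\in\cG(X^{j-1})$ are null-homotopic, and that their restrictions to the $(j-1)$-cells lie in a fixed compact set.
\begin{enumerate}
\item The classes $c_{\sigma}\Gamma_{\sigma}(x)$, for $(c,x)\in\Sigma(f)$, lie in a fixed compact subset of $\cE$.
\item Let $h=h_{0}(\cdot/n)$ with $h_{0}$ smooth. Suppose that $f'=uhf$ and $\|u-1\|\leq\epsilon$, where $\epsilon\geq1/n$ is small. Then there is a $B$-equivariant bijection $(c,x)\mapsto(c',x')$ from $\Sigma(f)$ onto $\Sigma(f')$ such that $c'_{\sigma}\Gamma_{\sigma}(x')$ is $C\epsilon$-close to $k_{\sigma}c_{\sigma}\Gamma_{\sigma}(x)$ for every $\sigma$. Here $k_{\sigma}$ is the value of $h$ at the first vertex of $\sigma$, and $C$ may depend on $h_{0}$.
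\end{enumerate}
\end{lemm}

\begin{proof}
(1) We may take the coordinates of $x$ in $[0,1]$. Then $\Gamma_{\sigma}(x)$ lies in a compact set, and $v(c_{\sigma})=(\delta x)_{\sigma}$ is bounded. The map $(\partial,v)$ is proper on $\cE$. Indeed, $\partial$ is a covering of a closed subgroup, and $v$ maps its kernel onto $\Z^{m}$ with finite fibers. So $c_{\sigma}$ also lies in a compact set.

(2) Put $c'_{\sigma}=[\hat uh]c_{\sigma}$, where $\hat u$ is formed on each cell. This is a system over $f'$, since $h$ extends to $X$ and $\hat u$ is close to $1$. We claim that
\begin{equation}\label{eqFlux}
v(c')-v(c)=\delta y,\qquad \max_{\tau}|y_{\tau}|\leq C\epsilon,
\end{equation}
for a cochain $y$ that does not depend on $c$.

As $\pi_{1}(K)=\pi_{2}(K)=0$, there is nothing to prove for $j\leq2$. Let $j\geq3$. Write $\omega=d\eta$ near $1\in K$, and $h_{0}^{*}\omega=d\zeta$ on $[0,1]^{d}$. Two applications of \eqref{eqPW}, together with Stokes' theorem, give the equality in \eqref{eqFlux} with
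\[
y_{\tau}=\int_{\tau}(uh,f)^{*}\vartheta+\int_{\tau}(u,h)^{*}\vartheta+\int_{\tau}u^{*}\eta+\int_{\tau/n}\zeta.
\]
The derivatives of $u$ and $h$ are $O(\epsilon)$, and those of $f$ are bounded. Because $\vartheta$ restricts to zero on each $\{k\}\times K$, every term in the first two integrands contains a derivative of $u$ or of $h$. The third integral is $O(\epsilon)$ and the last is $O(n^{1-j})$. This proves \eqref{eqFlux}.

Put $x'=x+y$. The map $(c,x)\mapsto(c',x')$ commutes with the action of $B$, so it is a bijection. The path
\[
t\mapsto c_{\sigma}\Gamma_{\sigma}(x+ty)\,\big(c_{\sigma}\Gamma_{\sigma}(x)\big)^{-1},\qquad 0\leq t\leq1,
\]
starts at $1$, and its boundary value stays within $C\epsilon$ of $1$. By uniqueness of path lifting, its end point is $C\epsilon$-close to $1$. Since $\|\hat uh-k_{\sigma}\|\leq C\epsilon$ on $\sigma$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propPos}]
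Choose $\theta<1$ with $\theta^{d}>\alpha$, and choose $A$ with $A\theta^{d}>d$. We construct random null-homotopic maps $f_{j}\in\cG(X^{j})$ whose restrictions to the $j$-cells lie in a compact set independent of $n$.

The values of $f_{0}$ at the vertices are independent, each with the Haar distribution. Given $f_{j-1}$, choose $(c,x)\in\Sigma(f_{j-1})/\Lambda$ according to the invariant probability measure. By Lemma \ref{lemmCompare}(1), the classes $c_{\sigma}\Gamma_{\sigma}(x)$ lie in a fixed compact set, which we may take to be $K$-invariant. Apply Lemma \ref{lemmFill} to this set. Fill the cells $\sigma$ independently, according to the measures $\nu_{c_{\sigma}\Gamma_{\sigma}(x)}$.

The fillings agree with $f_{j-1}\gamma^{x}$ on $X^{j-1}$. They therefore define a map $f_{j}$, and this map has the required properties. The transition is Borel, since Lemma \ref{lemmCompare}(2) with $h=1$ gives continuous local trivializations of $f\mapsto\Sigma(f)/\Lambda$. The couplings used below are given by explicit Borel formulas.

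Fix $h_{0}$ and put $h=h_{0}(\cdot/n)$. We show by induction that $f_{j}$ can be coupled with a copy $f'_{j}$ so that, with probability tending to $1$,
\begin{equation}\label{eqInduct}
\|f'_{j}(hf_{j})^{-1}-1\|\leq\epsilon_{j},\qquad \epsilon_{j}=C_{j}n^{-\theta^{j}},\quad C_{j}\geq1.
\end{equation}
For $j=0$ take $f'_{0}=hf_{0}$.

Suppose that the coupling has been constructed for $j-1$. On the event where \eqref{eqInduct} fails, let the two copies proceed independently. On its complement, use the bijection of Lemma \ref{lemmCompare}(2). Being equivariant, it carries the invariant measure of $\Sigma(f_{j-1})/\Lambda$ to that of $\Sigma(f'_{j-1})/\Lambda$.

By Lemma \ref{lemmFill} we can then couple the fillings, independently on each cell, so that
\[
\|F'_{\sigma}-k_{\sigma}F_{\sigma}\|\leq C\epsilon_{j-1}^{\theta}\qquad\forall\,\sigma,
\]
outside an event of probability at most $Cn^{d}\epsilon_{j-1}^{A}$. This probability tends to zero. Since $\|h-k_{\sigma}\|\leq C/n$ on $\sigma$ and the $F_{\sigma}$ are bounded, \eqref{eqInduct} holds for $j$.

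Put $g_{n}=f_{d}(n\,\cdot)$ and $g'_{n}=f'_{d}(n\,\cdot)$. On the event \eqref{eqInduct}, the function $g'_{n}(h_{0}g_{n})^{-1}-1$ is bounded by $\epsilon_{d}$ and has Lipschitz constant at most $n\epsilon_{d}$. Its $C^{\alpha}$ norm is therefore at most $Cn^{\alpha-\theta^{d}}$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoPos}]
Let $Q$ be a cube of any dimension, and let $C^{\alpha}(Q,K)$ be the closure of the smooth maps in the H\"older norm. This group contains all Lipschitz maps, as one sees by mollifying and projecting onto $K$.

Suppose first that $K$ is simply connected. If $\varphi$ is bounded and right uniformly continuous, Proposition \ref{propPos} gives
\[
\Exp\varphi(h_{0}g_{n})-\Exp\varphi(g_{n})\to0
\]
for every smooth $h_{0}$. The limit of $\Exp\varphi(g_{n})$ along a free ultrafilter is thus a mean that is invariant under a dense subgroup. Since $h\mapsto T_{h}\varphi$ is continuous in the supremum norm, this mean is invariant under the whole group.

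A general $K$ is finitely covered by $K_{1}\times T$, with $K_{1}$ simply connected and $T$ a torus. Smooth maps on $Q$ lift to this covering. So $C^{\alpha}(Q,K)$ is amenable by Proposition \ref{propPermanence}.

Finally, embed $M$ in the interior of a cube $Q$. The identity component of $C^{\alpha}(M,K)$ is open and is generated by exponentials. Every smooth map $M\to\kk$ extends to $Q$. Hence restriction maps $C^{\alpha}(Q,K)$ onto a dense subgroup of this component, which is therefore amenable. The group of components is the group $[M,K]$ of homotopy classes, which is nilpotent (see \cite{Whitehead}, Chapter X). Proposition \ref{propPermanence}(1) completes the proof.
\end{proof}

\begin{rema}
The error in Proposition \ref{propPos} has size slightly more than $1/n$ and varies on the scale $1/n$. This is why the argument reaches every $\alpha<1$ but not $\alpha=1$.
\end{rema}

\section{Applications to Gauge Groups and Invariant States}\label{secAppl}

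We now combine the two main theorems.

\begin{theo}\label{theoThreshold}
Let $d\geq3$ and let $K$ be non-abelian. Let $G$ be one of the groups $C^{s}(M,K)$ with $s\geq0$, or $W^{s,p}(M,K)$ with $1\leq p<\infty$ and $sp>d$.
\begin{enumerate}
\item If $s<1$, then $G$ is amenable. Every pointwise norm continuous action of $G$ on a unital $C^{*}$-algebra has an invariant state.
\item If $s>1$, then $G$ is not amenable. It has a pointwise norm continuous action on a commutative unital $C^{*}$-algebra with no invariant state.
\end{enumerate}
\end{theo}

\begin{proof}
(1) Choose $s<\alpha<1$. The inclusion of $C^{\alpha}(M,K)$ in $G$ is continuous and has dense image. So $G$ is amenable by Theorem \ref{theoPos} and Proposition \ref{propPermanence}. Averaging any state with an invariant mean gives an invariant state (see \cite{CG}, Section 2).

(2) Choose $1<s'<s$. The algebras $C^{s}(M)$ and $W^{s,p}(M)$ are continuously embedded in $W^{s',1}(M)$, so Theorem \ref{theoNeg} applies. For the last assertion, let $G$ act by translations on its algebra of complex bounded right uniformly continuous functions.
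\end{proof}

\begin{coro}\label{coroGauge}
Let $d\geq3$, let $K$ be non-abelian and let $P$ be a smooth principal $K$-bundle over $M$. The group of gauge transformations of $P$ of class $H^{s}$ is not amenable for any $s>d/2$. The group of those of class $C^{k}$ is not amenable for any $k\geq2$.
\end{coro}

\begin{proof}
Note that $d/2>1$. In the proof of Theorem \ref{theoNeg}, choose a chart over which $P$ is trivial. The functions $F_{z}$ depend only on the restriction of a map to a cube in this chart, and the $h_{z}$ have compact support in the chart. So both make sense for smooth gauge transformations of $P$, and properties (1) and (2) of the theorem still hold. Smooth gauge transformations are dense in the groups under consideration, and we conclude as before.
\end{proof}

\begin{rema}
For the trivial bundle with $K=SU(n)$, $n\geq2$, Corollary \ref{coroGauge} answers the question of Carey and Grundling \cite{CG} for all their groups of finite differentiability over a base of dimension at least three, except $C^{1}$. It also shows that Pestov's theorem \cite{Pestov2} on Sobolev loop groups has no analogue for the Hilbert--Lie groups $H^{s}(M,K)$ in these dimensions. We do not know whether the groups $C^{1}(M,K)$ and $W^{1,p}(M,K)$, $p>d\geq3$, are amenable.
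\end{rema}

\end{document}
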